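\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\supp}{supp}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
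\title[Cauchy collocation and M\"untz spaces]{Cauchy Collocation and the Isomorphic\\Classification of M\"untz Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Does every M\"untz space have a Schauder basis? We show that it does, in $C[0,1]$ and in $L^p(0,1)$ for $1\le p<\infty$, by determining these spaces up to isomorphism. The proof rests on a collocation theorem for the Cauchy kernel. Given finitely many positive exponents, we place one node next to each exponent and interpolate Laplace transforms at these nodes. After a change of variable, the resulting projection differs from a truncated sine kernel by an operator of uniformly bounded norm. The exponents may cluster and may have arbitrarily long gaps. It follows that there are exactly two isomorphism types of M\"untz spaces in $C[0,1]$: the space $c_0$ and the $c_0$-sum of the spaces of trigonometric polynomials. The analogous dichotomy holds in $L^1$. For $1<p<\infty$, every M\"untz space is complemented and isomorphic to $\ell^p$. At the two endpoints, a M\"untz space is complemented exactly when its exponents are quasi-lacunary.
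\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We consider a sequence $\Lambda$ of exponents $0\le\lambda_1<\lambda_2<\cdots$ that satisfies the \emph{M\"untz condition}
\begin{equation}\label{eq:muntz}
 \sum_{\lambda_j>0}\frac1{\lambda_j}<\infty.
\end{equation}
The \emph{M\"untz space} $M^p_\Lambda$ is the closed linear span of the monomials $x^{\lambda_j}$ in $L^p(0,1)$ when $1\le p<\infty$, and in $C[0,1]$ when $p=\infty$. The scalars may be real or complex. By M\"untz's theorem, \eqref{eq:muntz} makes this a proper subspace \cite{BE95}.

The monomials form a basis of $M^p_\Lambda$ only for lacunary exponents \cite{GM66}. Here we ask whether $M_\Lambda^p$ always has some Schauder basis, and which Banach spaces occur as M\"untz spaces. These are the basis problem and the isomorphism problem that remain open in the monograph of Gurariy and Lusky \cite{GL05}. The answers involve only the clustering number
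\[
 d(\Lambda)=\sup_{r>0}\#(\Lambda\cap[r,2r]).
\]
It is finite exactly when $\Lambda$ is \emph{quasi-lacunary}, that is, a finite union of lacunary sequences. The squares are the standard example with $d(\Lambda)=\infty$.

We write $\TT_n^p$ for the trigonometric polynomials of degree at most $n$ with the norm of $L^p(\T)$, and we put
\[
 Z_p=\Bigl(\sum_{n\ge1}\TT_n^p\Bigr)_p .
\]
Here and below, $(\sum Y_n)_p$ is the $\ell^p$-sum for $p<\infty$ and the $c_0$-sum for $p=\infty$.

\subsection{Collocation and the classification}
Theorem~\ref{thm:classification} solves both problems. For every sequence satisfying \eqref{eq:muntz}, it gives $M_\Lambda^p\simeq\ell^p$ when $1<p<\infty$, and
\[
 M^1_\Lambda\simeq\begin{cases}\ell^1,&d(\Lambda)<\infty,\\ Z_1,&d(\Lambda)=\infty,\end{cases}
 \qquad
 M^\infty_\Lambda\simeq\begin{cases}c_0,&d(\Lambda)<\infty,\\ Z_\infty,&d(\Lambda)=\infty.\end{cases}
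\]
Each of these spaces has a basis. For instance, the exponents $j^2$, $j^3$, and $e^{\sqrt j}$ generate isomorphic subspaces of $C[0,1]$.

The method resembles a construction of Krishtal and Wu \cite{KW26}. They pass to a logarithmic variable, in which their systems become translates of one totally positive kernel, and choose one interpolation node near each center. For uniformly separated centers, this gives bounds that do not depend on the number of centers or on the lengths of the gaps. For M\"untz spaces, we replace $x^\lambda$ by $e^{-\lambda t}$ and fix $n$ exponents. For nodes $\mu_1,\ldots,\mu_n>0$, we define $Pf\in\operatorname{span}\{e^{-\lambda_jt}\}$ by
\begin{equation}\label{eq:collocation}
 \int_0^\infty(f-Pf)(t)\,e^{-\mu_it}\,dt=0,\qquad 1\le i\le n.
\end{equation}
At a double node we also test against $te^{-\mu_it}$. For distinct nodes, the normalized matrix of this problem is the totally positive collocation matrix
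\begin{equation}\label{eq:cauchy}
 \frac{\sqrt{\mu_i\lambda_j}}{\mu_i+\lambda_j}=\varphi(\log\mu_i-\log\lambda_j),\qquad
 \varphi(u)=\frac1{2\cosh(u/2)}.
\end{equation}

Separated centers correspond to lacunary exponents. For them, the choice $\mu_j=\lambda_j$ already gives a uniformly invertible matrix \cite[Remark~3.2]{KW26}. Inside a cluster, no choice of nodes does so, and the coefficient estimate behind the alternation argument of \cite{KW26} fails. We therefore estimate the function $Pf$ in place of its coefficients, and we choose the nodes by an explicit selection rule. The freedom to move the nodes is now essential. If $\mu_j=\lambda_j$ and the exponents coalesce, $P$ becomes a partial sum operator for Laguerre functions, and these operators are uniformly bounded only for $4/3<p<4$ \cite{AW65}.

Our nodes satisfy $\lambda_{j-1}\le\mu_j\le\lambda_{j+1}$. Theorem~\ref{thm:collocation} shows that, after a change of variable, $P$ is the sum of a truncated sine kernel and an operator whose norm on $L^\infty$ is bounded by an absolute constant. A variant with the same proof applies to $p<\infty$. Locally, the sine kernel is a Dirichlet kernel, and this is how trigonometric polynomials enter the classification.

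\subsection{Consequences for projections}
The collocation theorem also decides which M\"untz spaces are complemented. For $1<p<\infty$, all of them are. In $L^1(0,1)$ and in $C[0,1]$, the condition $d(\Lambda)<\infty$ is necessary and sufficient (Corollary~\ref{cor:complemented}). For an arbitrary finite set $\Lambda$ of positive exponents, the least norm of a projection from $C[0,1]$ onto the span of the monomials is comparable to $\log(1+d(\Lambda))$, with absolute constants (Corollary~\ref{cor:constant}).

\subsection{Relation to earlier work}
Gurariy and Matsaev \cite{GM66} treat lacunary exponents. Gurariy and Lusky \cite{GL05} identify the quasi-lacunary spaces with $\ell^p$ and $c_0$, so that part of the classification is known; see \cite{GaL18} for sharper estimates in the lacunary case. General M\"untz spaces in $C[0,1]$ embed into $c_0$ by work of Wojtaszczyk, Werner, and Martiny \cite{Mar20,Wer}. Uncomplemented examples were constructed by Newman \cite{New84} in $C[0,1]$ and by Al Alam \cite{AA08} in $L^1$. Newman's example and Sobczyk's theorem show that at least two isomorphism types occur in $C[0,1]$. Our dichotomy is similar in form to Lusky's classification of weighted spaces of holomorphic functions \cite{Lus06}.

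Ludkowski \cite{Lud16a,Lud16b} states that $M^p_\Lambda$ has a basis when $1<p\le\infty$ and $\inf_j(\lambda_{j+1}-\lambda_j)>0$. The argument for the uniform norm uses \cite[Lemma~12]{Lud16a}, according to which trigonometric polynomials of degree $n$ approximate the whole unit ball of an infinite-dimensional space with an error tending to zero. That would make the ball relatively compact, so we do not regard this case as settled there. We use neither paper. Our theorem needs no gap condition, includes $p=1$, and identifies the space.

Several tools are borrowed. The connection between M\"untz spaces and Blaschke products is classical; see \cite{FL17}. A double contour integral for the kernel of \eqref{eq:collocation} appears in the work of Borodin and P\'ech\'e on random matrices \cite{BP08}. Extracting a sine kernel from two crossing contours is a standard method in that field \cite{Oko02}. In weighted polynomial interpolation, Szabados \cite{Sza97} obtained logarithmic Lebesgue constants by adding two nodes, an effect similar to that of our selection on a single cluster. The passage to infinitely many exponents combines dilations, as in \cite{God09}, with blocking in the manner of \cite{JZ72} and Pe\l czy\'nski's decomposition method \cite{Pel60}. The classical theorems of Banach space theory that we quote by name can be found in \cite{Woj91}.

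Section~\ref{sec:prelim} introduces the scale functions, selects the nodes, and reduces the problem to finitely many exponents. Section~\ref{sec:main} proves the collocation theorem and derives the classification. Section~\ref{sec:endpoint} shows that the two endpoint types are different and gives the results on projections.

\section{Normalization, node selection, and localization}\label{sec:prelim}
This section contains the estimates for finite sets of exponents on which the collocation theorem depends, followed by two Banach space lemmas that transfer uniform finite-dimensional bounds to infinite sequences.

Constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend at most on $p$, and so do the positive constants $c$ and $C$ unless we say otherwise. A Banach space $X$ \emph{factors through} $Y$ with constant $K$ if there are operators $\alpha:X\to Y$ and $\beta:Y\to X$ with $\beta\alpha=\Id$ and $\norm\alpha\norm\beta\le K$. A family of spaces factors \emph{uniformly} if one constant serves for all its members. We write $\sinc u=\sin u/(\pi u)$.

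\subsection{The exponential model}
The map $f\mapsto e^{-t/p}f(e^{-t})$ is an isometry into $L^p(0,\infty)$ that sends $x^\lambda$ to $e^{-(\lambda+1/p)t}$. The shift of the exponents affects neither \eqref{eq:muntz} nor the finiteness of $d(\Lambda)$. For $p=\infty$, a zero exponent adds a one-dimensional summand, which changes none of our conclusions. From now on, all exponents are positive, and $X^p_\Lambda$ is the closed span of $\{e^{-\lambda t}:\lambda\in\Lambda\}$ in $L^p(0,\infty)$.

For a nonempty finite set $\Lambda$ and $r>0$, we define
\[
 B(z)=\prod_{\lambda\in\Lambda}\frac{\lambda-z}{\lambda+z},\qquad
 \tau(r)=\sum_{\lambda\in\Lambda}\frac{2\lambda}{\lambda^2+r^2},\qquad
 \nu(r)=-r^2\tau'(r)=\sum_{\lambda\in\Lambda}\frac{4\lambda r^3}{(\lambda^2+r^2)^2},
\]
and
\[
 N(r)=1+\nu(r),\qquad w(r)=\frac{N(r)}r,\qquad T(r)=\tau(r)+\frac1r .
\]
Then $B(ir)=\exp(-i\int_0^r\tau)$, and $T$ is a decreasing bijection of $(0,\infty)$ with $rT'(r)=-w(r)$. Each term of $\nu(r)$ lies between $\min\{\lambda/r,(r/\lambda)^3\}$ and four times this number. This observation and termwise differentiation give
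\begin{equation}\label{eq:slow}
 \sup_rN(r)\asymp d(\Lambda),\qquad
 -1\le\frac{r\nu'}{\nu}\le3,\qquad -1\le\frac{rN'}{N}\le3 .
\end{equation}
In particular, $\nu$, $N$, and $w$ change by bounded factors when $r$ does. Integrating $rT'=-w$ near either endpoint, we obtain
\begin{equation}\label{eq:T-distance}
 y\,|T(y)-T(r)|\gtrsim\min\{1,|\log(y/r)|\}\,\bigl(N(y)+y\,w(r)\bigr),\qquad y,r>0.
\end{equation}

\begin{lemma}\label{lem:blaschke}
Let $y=|z|>0$ and $\sigma=\Re z/y$. Repeated exponents are allowed.
\begin{enumerate}
\item If $\sigma\ge0$, then $|B(z)|\le e^{-\tau(y)\Re z}$.
\item If $|\sigma|\le1/2$, or if $|\log(y/\lambda)|\ge1$ for every $\lambda\in\Lambda$, then
$\bigl|\log|B(z)|+\tau(y)\Re z\bigr|\le2|\sigma|^3\nu(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We put $a_\lambda=2\lambda y/(\lambda^2+y^2)=1/\cosh\log(y/\lambda)$. Then
\[
 \log|B(z)|=-\sum_\lambda\artanh(\sigma a_\lambda),\qquad
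 \sum_\lambda a_\lambda=y\tau(y),\qquad \sum_\lambda a_\lambda^3\le2\nu(y).
\]
Part (i) follows from $\artanh u\ge u$ for $u\ge0$. In (ii) we have $|\sigma a_\lambda|\le2/3$, and $|\artanh u-u|\le|u|^3$ in this range.
\end{proof}

We will construct holomorphic functions of prescribed size by means of the elementary bound
\begin{equation}\label{eq:stieltjes}
 \int_0^\infty\Bigl|\frac z{y+z}-\one_{\{y<|z|\}}\Bigr|\frac{dy}y\lesssim1,\qquad|\arg z|\le\frac{3\pi}4 .
\end{equation}

\subsection{One node for each exponent}
We define
\[
 \omega(r)=\exp\Bigl(\frac12\int_0^r\frac{\nu(y)}{N(y)}\frac{dy}y\Bigr),\qquad
 E=\{\log y:\nu(y)\ge1\}.
\]
The function $\omega$ increases, and $\omega(r)/\sqrt r$ decreases. The set $E$ contains $\log\lambda$ for every $\lambda\in\Lambda$. The next lemma moves the exponents so that a rational function built from the old and new positions has size $\omega/\sqrt N$.

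\begin{lemma}\label{lem:nodes}
Let $\Lambda=\{\lambda_1<\cdots<\lambda_n\}$. There are nodes $0<\mu_1\le\cdots\le\mu_n$ with the following properties.
\begin{enumerate}
\item For every $r>0$, the numbers $\#\{j:\lambda_j\le r\}$ and $\#\{j:\mu_j\le r\}$ differ by at most one.
\item For $|\arg z|\le3\pi/4$, the function
$W(z)=\prod_{j}\frac{1+z/\lambda_j}{1+z/\mu_j}$
satisfies $|W(z)|\asymp\omega(|z|)/\sqrt{N(|z|)}$.
\item There is an absolute constant $\beta_0\ge2$ such that $\dist(\log\mu_j,E)\le\beta_0-1$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the variable $u=\log r$ and put $u_j=\log\lambda_j$ and $h=\log(\omega/\sqrt N)$. If $\nu_j$ denotes the $j$th term of $\nu$, differentiation gives
\[
 h'(u)=\frac1N\sum_j\nu_j\tanh(u-u_j),\qquad |h'|\le\frac\nu N<1,\qquad h(-\infty)=0.
\]
The points $u_j$ divide the line into closed intervals $I_0,\ldots,I_n$, where $I_j$ has left endpoint $u_j$ for $j\ge1$. On $I_j$ we split $\nu=\nu^-+\nu^+$ according to $i\le j$ and $i>j$. The two parts are comparable to
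\[
 a_j(u)=\sum_{i\le j}e^{u_i-u}\quad\mbox{and}\quad b_j(u)=\sum_{i>j}e^{3(u-u_i)}.
\]
We let $\kappa_j(u)$ be $1$, $0$, or $-1$ according as $a_j(u)$, $1$, or $b_j(u)$ is the largest of these three numbers. Ties are broken arbitrarily. The function $\kappa_j$ is nonincreasing, and
\begin{equation}\label{eq:slope}
 \int_{I_j}|h'-\kappa_j|\,du\lesssim1 .
\end{equation}
Indeed, $h'$ differs from $(\nu^--\nu^+)/N$ by at most $2e^{-2\dist(u,\partial I_j)}$. The difference between this quotient and $\kappa_j$ is bounded by a constant times the ratio of the second largest of $a_j,1,b_j$ to the largest. That ratio has a bounded integral, because the three functions are multiples of $e^{-u}$, $1$, and $e^{3u}$.

By \eqref{eq:slope}, the numbers $h_j=\sup_{I_j}h$ are finite. We claim that
\begin{equation}\label{eq:one-side}
 \min\{h_{j-1},h_j\}\le h(u_j)+C,\qquad1\le j\le n.
\end{equation}
With $a=a_{j-1}(u_j)$ and $b=b_j(u_j)$, we have $a_j(u_j)=1+a$ and $b_{j-1}(u_j)=1+b$. If $a\le b$, then $\kappa_j\le0$ to the right of $u_j+1$, and \eqref{eq:slope} bounds $h_j$. If $a>b$, then $\kappa_{j-1}\ge0$ to the left of $u_j-1$, and \eqref{eq:slope} bounds $h_{j-1}$.

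We now form the envelope
\[
 g(u)=\min_{0\le j\le n}\bigl(h_j+\dist(u,I_j)\bigr).
\]
Both $g$ and $h$ are $1$-Lipschitz, and $g\ge h$. We also have $g\le h+C$. To see this, we take $u\in I_j$. If $\kappa_j(u)=0$, then $g(u)\le h_j\le h(u)+C$ by \eqref{eq:slope}. If $\kappa_j(u)=1$, then $j\ge1$, and \eqref{eq:one-side} and \eqref{eq:slope} give
\[
 g(u)\le g(u_j)+u-u_j\le h(u_j)+u-u_j+C\le h(u)+C'.
\]
The case $\kappa_j(u)=-1$ is symmetric.

The function $g(u)-\sum_i(u-u_i)_+$ is a minimum of concave functions. It is therefore concave, and it is piecewise linear with integer slopes that decrease from $0$ to $-n$. We define the numbers $\log\mu_i$ to be its corners, counted with multiplicity. Thus
\[
 g(u)=g(-\infty)+\sum_i(u-u_i)_+-\sum_i(u-\log\mu_i)_+,\qquad g(-\infty)=O(1).
\]
The difference of the counting functions is $g'$, which proves (i). Moreover,
\[
 \log W(z)=\int_0^\infty g'(\log y)\frac z{y+z}\frac{dy}y,
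\]
so (ii) follows from \eqref{eq:stieltjes} and $g=h+O(1)$. Finally, suppose that an interval of length $2D$ centered at $\log\mu_j$ misses $E$. On this interval $|h'|\le1/2$, while $g$ is concave and has a corner at the center. Hence $g'=1$ on the left half or $g'=-1$ on the right half. Since $g-h$ is bounded, $D\lesssim1$. This proves (iii).
\end{proof}

We write $B_\mu,\tau_\mu,\nu_\mu$ for the functions formed with the nodes. The terms of $y\tau(y)$ and $\nu(y)$ are uniformly bounded unimodal functions of $\lambda$. Summation by parts and (i) therefore give
\begin{equation}\label{eq:mu-comparison}
 y\,|\tau_\mu(y)-\tau(y)|+|\nu_\mu(y)-\nu(y)|\lesssim1,\qquad y>0.
\end{equation}

\subsection{Compactness and localization}
In this subsection, $\Lambda$ is infinite and satisfies \eqref{eq:muntz}. We write $X=X_\Lambda^p$, denote the span of the first $n$ exponentials by $X_n$, and use $\norm f_I$ for the norm in $L^p(I)$. The following estimate is a form of the Clarkson--Erd\H os--Schwartz phenomenon \cite{BE95}. We include the short proof.

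\begin{lemma}\label{lem:smooth}
For every $\delta>0$ there is a constant $C_{\delta,\Lambda}$ such that
$|f(t)|+|f'(t)|\le C_{\delta,\Lambda}\,e^{-\lambda_1t/2}\norm f_p$ for all $f\in X$ and $t\ge\delta$.
\end{lemma}
\begin{proof}
We may take $f\in X_n$. Let $\Phi$ be the Laplace transform of $e^{-t}f(t)$, and let $B_1$ be the Blaschke product for the exponents $\lambda_j+1$, $j\le n$. The rational function $\Phi/B_1$ has no poles in the left half-plane, vanishes at infinity, and is bounded by $\norm f_p$ on the imaginary axis. Hence $|\Phi|\le\norm f_p|B_1|$ in that half-plane. We invert the transform along the rays $-1-\lambda_1/2+\R_+e^{\pm3\pi i/4}$. There $|B_1(z)|\le\prod_{j\ge1}(1+C_\Lambda|z|/\lambda_j)=e^{o(|z|)}$, so the inversion integral and its derivative satisfy the asserted bounds.
\end{proof}

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}
\item If the spaces $X_n$ factor uniformly through a Banach space $Y$, then $X$ factors through $(\sum Y)_p$.
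\item Let $F_1,F_2,\ldots$ be finite-dimensional spaces, and let $K,K_1,K_2,\ldots$ be constants. Suppose that, for every $m$ and every $\delta>0$, there are operators $J:F_m\to X$ and $L:X\to F_m$ and a number $\delta'\in(0,\delta)$ with
\[
 LJ=\Id,\qquad\norm J,\norm L\le K,\qquad\norm{Lf}\le K_m\norm f_{(\delta',\delta)}.
\]
Then $(\sum F_m)_p$ factors through $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p<\infty$, we put $X^0=X$ and $\pi_\lambda=\Id$. For $p=\infty$, we put $X^0=\{f\in X:f(0)=0\}$ and $\pi_\lambda f=f-f(0)e^{-\lambda t}$, $\lambda\in\Lambda$. It suffices to prove both conclusions for $X^0$. On this space we define
$A_\varepsilon f=\pi_\lambda\bigl(f(\cdot+\varepsilon)\bigr)$, where $\lambda$ is the first exponent exceeding $1/\varepsilon$. Then $\norm{A_\varepsilon f}\le2\norm f_{(\varepsilon,\infty)}$, and $A_\varepsilon\to\Id$ strongly as $\varepsilon\to0$.

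By Lemma~\ref{lem:smooth}, translation by $\varepsilon/2$ is compact from $X$ to $X_\Lambda^2$ and from $X^2_\Lambda$ to $X$. Inserting the orthogonal projections onto $X_n$ between these two maps shows that $A_\varepsilon$ is a norm limit of operators with ranges in the spaces $X^0\cap X_n$. Compactness gives $\norm{\one_{(0,\delta)}A_\varepsilon}\to0$ as $\delta\to0$. Lemma~\ref{lem:smooth} gives $\norm{\one_{(\delta,\infty)}(\Id-A_\varepsilon)}\to0$ as $\varepsilon\to0$.

We fix a small $\eta>0$ and put $\eta_m=4^{-m}\eta$. These properties allow us to choose $\delta_1>\varepsilon_1>\delta_2>\varepsilon_2>\cdots$ successively, with $\delta_{m+1}\le\delta_m/2$, so that the operators $A_m=A_{\varepsilon_m}$ satisfy
\[
 \norm{\one_{(\delta_m,\infty)}(\Id-A_m)},\quad\norm{\one_{(0,\delta_m)}A_l},\quad
 \norm{A_lA_m-A_l},\quad\norm{A_mA_l-A_l}\ \le\ \eta_m\qquad(l<m).
\]
We set $A_m=0$ and $\delta_m=\infty$ for $m\le0$, and $V_m=A_m-A_{m-1}$. Outside $(\delta_{m+1},\delta_{m-1})$, the function $V_mf$ has norm $O(\eta_m)\norm f$. For $p<\infty$, its norm inside this interval is at most $2\norm f_{(\delta_{m+1},\delta_{m-2})}$. For $p=\infty$, we have $\norm{V_m}\le4$ and $V_mf\to0$. Consequently, the maps
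\begin{equation}\label{eq:analysis-synthesis}
 f\longmapsto(V_mf)_m\quad\mbox{and}\quad(g_m)_m\longmapsto\sum_mV_mg_m
\end{equation}
between $X^0$ and $(\sum X^0)_p$ are bounded.

For (i), we put $\widetilde V_m=V_{m-1}+V_m+V_{m+1}$, so that $\norm{\widetilde V_mV_m-V_m}=O(\eta_m)$. We choose $V_m'$ with range in some $X^0\cap X_{n_m}$ and $\norm{V_m'-V_m}\le\eta_m$. Let $\beta_m\alpha_m$ be the given factorization of the identity of $X_{n_m}$. The operator
$\sum_m\widetilde V_m\pi_{\lambda_1}\beta_m\alpha_mV_m'$
passes through $(\sum Y)_p$ by \eqref{eq:analysis-synthesis}. It equals $\Id+O(\eta)$ and is thus invertible for small $\eta$.

For (ii), we may assume that each $J$ maps into $X^0$, at the cost of increasing $K$. Indeed, $L\pi_\lambda J\to\Id$ as $\lambda\to\infty$, so $J$ can be replaced by $\pi_\lambda J(L\pi_\lambda J)^{-1}$. We add two requirements to the induction. After choosing $A_{m-1}$, we take a pair $J_m,L_m$ for $F_m$ with $\delta$ so small that $\norm{L_mA_l}\le\eta_m$ for $l<m$. We then take $\varepsilon_m$ so small that also $\norm{L_l(\Id-A_m)}\le\eta_m$ for $l\le m$. It follows that
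\[
 \norm{L_mV_m-L_m}=O(\eta_m),\qquad\norm{L_lV_m}=O(\eta_{\max\{l,m\}})\quad(l\ne m).
\]
By \eqref{eq:analysis-synthesis}, the maps $(a_m)\mapsto\sum_mV_mJ_ma_m$ and $f\mapsto(L_mf)$ are bounded. Their composition is $\Id+O(K\eta)$, which is invertible for small $\eta$.
\end{proof}

\subsection{The trigonometric sums}
We use two results of Pe\l czy\'nski \cite{Pel60}. If $X$ and $Y$ factor through each other and $Y\simeq(\sum Y)_p$, then $X\simeq Y$. An infinite-dimensional space that factors through $\ell^p$, $p<\infty$, or through $c_0$ is isomorphic to that space. We also use the fact that a finite-dimensional subspace of an $L^p$ space is contained in a subspace $2$-isomorphic to some $\ell^p_m$. The same holds, with $p=\infty$, in $C[0,1]$ and in $c_0$.

The next lemma is essentially known. We derive it from the existence of bases in the disk algebra, due to Bochkarev \cite{Boc74}, and in $H^1$, due to Billard \cite{Bil72}.

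\begin{lemma}\label{lem:model}
For $1\le p\le\infty$, we have $Z_p\simeq(\sum Z_p)_p$. The spaces $Z_1$ and $Z_\infty$ have Schauder bases.
\end{lemma}
\begin{proof}
The substitution $\theta\mapsto k\theta$ embeds $\TT^p_n$ isometrically into $\TT^p_{kn}$, and averaging over rotations is a contractive projection onto the image. Hence $(\sum Z_p)_p$ factors through $Z_p$, and the decomposition method gives the first assertion. In particular, the complex space $Z_p$, regarded as a real space, is isomorphic to the real one. It is thus enough to find a basis for complex scalars.

Let $\mathcal A$ be $H^1$ or the disk algebra, and let $F_m$ be the span of the first $m$ elements of a basis of $\mathcal A$. Let $Y$ be the sum $(\sum F_m)_p$ in which every $F_m$ is repeated infinitely often. Concatenation gives a basis of $Y$. The space $\mathcal P_n\subset\mathcal A$ of polynomials of degree at most $2n$ is isometric to $\TT_n^p$. The Fej\'er means $\sigma_n$, with multipliers $(1-j/2n)_+$, converge to the identity uniformly on the unit ball of $F_m$. Using the basis projections, we see that each $F_m$ factors through some $\mathcal P_n$, with a uniform constant.

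Conversely, we put $(\mathcal Ra)(z)=z^{2n}a(1/z)$ for $a\in\mathcal P_n$. The identity $a=\sigma_na+\mathcal R\sigma_n\mathcal Ra$, an observation of Bourgain and Pe\l czy\'nski (see \cite{Woj91}), factors $\mathcal P_n$ uniformly through $\mathcal A\oplus\mathcal A$. Since the basis projections converge strongly, we can replace $\mathcal A$ by some $F_m$. Thus $Y$ and $Z_p$ factor through each other, and $Z_p\simeq Y$.
\end{proof}

\section{Collocation and the structure of M\"untz spaces}\label{sec:main}
We begin with the collocation theorem for finitely many exponents. We then use it to compare exponential sums with trigonometric polynomials in both directions, which leads to the classification.

\subsection{Collocation for arbitrary exponents}
For a finite set $\Lambda$, we introduce a new coordinate and the associated change of variable:
\[
 x(r)=\int_1^rN(y)\frac{dy}y,\qquad(Uf)(x(r))=r^{-1/p}f(T(r)).
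\]
Since $dx=r\,|dT|$, the map $U$ is an isometry of $L^p(0,\infty)$ onto $L^p(\R)$. Throughout this section, the variables are related by
\[
 t=T(r),\quad s=T(\rho),\quad x=x(r),\quad x'=x(\rho),\quad\Delta=|\log(r/\rho)|.
\]
We denote by $S$ the operator on $L^p(\R)$ with the symmetric kernel $\sinc(x-x')\one_{\{\Delta\le2\}}$.

\begin{theorem}\label{thm:collocation}
Let $\Lambda\subset(0,\infty)$ be a nonempty finite set, and let $1\le p\le\infty$. There is a projection $P$ of $L^p(0,\infty)$ onto $X_\Lambda^p$, given by a real kernel, such that $UPU^{-1}=S+R$ and the following assertions hold.
\begin{enumerate}
\item The norm of $R$ on $L^p(\R)$ is bounded by a constant depending only on $p$.
\item If $\Delta\le2$, then the kernel of $R$ satisfies $|R(x,x')|\lesssim N(r)^{-1/2}$.
\end{enumerate}
For $p=\infty$, one can take the collocation projection \eqref{eq:collocation} at the nodes of Lemma~\ref{lem:nodes}.
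\end{theorem}
\begin{proof}
We write the kernel of $P$ as a double contour integral and move the contours through the approximate saddle points $\pm ir$ and $\pm i\rho$. For comparable $r$ and $\rho$, this produces the sine kernel. For distant $r$ and $\rho$, it gives integrable bounds, apart from one range in the case $p=\infty$. The last step treats that range.

\emph{The projection.}
For $p=\infty$, we put
\[
 q=\infty,\qquad v=\frac{\sqrt N}\omega,\qquad
 G(z)=\prod_j\frac{1-z/\mu_j}{1+z/\lambda_j}=\frac{B(z)}{W(-z)}=\frac{B_\mu(z)}{W(z)}.
\]
For $p<\infty$, we let $q\in(1,\infty]$ be the conjugate exponent and put
\[
 \vartheta=\frac12-\frac1q,\qquad v=w^\vartheta,\qquad
 G(z)=B(z)\,z^{-\vartheta}\exp\Bigl(\vartheta\int_0^\infty\frac{N'(y)}{N(y)}\frac{z\,dy}{y+z}\Bigr),\quad z\notin(-\infty,0].
\]
In both cases, $q'$ is the exponent conjugate to $q$, $G(\bar z)=\overline{G(z)}$, and $|rv'/v|\le1$. With $y=|z|$, Lemmas~\ref{lem:blaschke} and~\ref{lem:nodes}, together with \eqref{eq:stieltjes} and \eqref{eq:mu-comparison}, give
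\begin{align}
 |G(z)/B(z)|&\asymp v(y),&&\pi/4\le|\arg z|\le3\pi/4,\label{eq:G1}\\
 |G(z)|&\lesssim v(y)e^{-\tau(y)\Re z},&&\Re z\ge0.\label{eq:G2}
\end{align}
For $p=\infty$, we also have
\begin{equation}\label{eq:G3}
 |G(z)|^{-1}\lesssim v(y)^{-1}e^{\tau(y)\Re z}\qquad\mbox{if }\Re z\le0\mbox{ or }\dist(\log y,E)\ge\beta_0 .
\end{equation}
In the left half-plane this follows from $1/G(z)=W(-z)B(-z)$. In the right half-plane we apply Lemma~\ref{lem:blaschke}(ii) to $B_\mu$, using Lemma~\ref{lem:nodes}(iii) and $\nu_\mu(y)\lesssim1$.

For $t,s>0$, we put $F(\zeta)=G(\zeta)e^{t\zeta}$ and $F^*(z)=e^{-sz}/G(z)$, and we define the real kernel
\begin{equation}\label{eq:kernel}
 K(t,s)=\frac1{(2\pi i)^2}\int_{\Gamma'}\int_\Gamma\frac{F(\zeta)F^*(z)}{z-\zeta}\,d\zeta\,dz .
\end{equation}
Here $\Gamma=c_1+\R_+e^{\pm3\pi i/4}$ and $\Gamma'=2c_1+\R_+e^{\pm\pi i/4}$, where $2c_1>0$ is smaller than all exponents and nodes. All unbounded contours are oriented upwards.

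For $p=\infty$, we set $Pf(t)=\int_0^\infty K(t,s)f(s)\,ds$. Taking residues in $\zeta$ gives
\[
 K(t,s)=\sum_je^{-\lambda_jt}g_j(s),\qquad
 g_j(s)=\frac{\operatorname{Res}_{-\lambda_j}G}{2\pi i}\int_{\Gamma'}\frac{e^{-sz}\,dz}{G(z)(z+\lambda_j)}.
\]
Integration against $e^{-\lambda_ks}$ replaces $e^{-sz}$ by $1/(z+\lambda_k)$. Closing $\Gamma'$ to the left then gives $\int_0^\infty g_je^{-\lambda_ks}\,ds=\delta_{jk}$, so $P$ is a projection onto $X_\Lambda^\infty$. Closing $\Gamma'$ to the right in the formula for $g_j$ shows that the $g_j$ are combinations of the $n$ test functions in \eqref{eq:collocation}. Thus $P$ is the collocation projection.

For $p<\infty$, we use the transposed operator $Pf(s)=\int_0^\infty K(t,s)f(t)\,dt$. Taking residues in $z$ gives
\[
 K(t,s)=\sum_jg_j(t)e^{-\lambda_js},\qquad
 g_j(t)=-\frac1{2\pi i\,G'(\lambda_j)}\int_\Gamma\frac{G(\zeta)e^{t\zeta}}{\lambda_j-\zeta}\,d\zeta .
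\]
After integration against $e^{-\lambda_kt}$, we may close $\Gamma$ to the right because $G(\zeta)=O_\Lambda(|\zeta|^{1/2})$ at infinity. The result is again $\delta_{jk}$. The estimates below show that $P$ is bounded, so it is a projection onto $X^p_\Lambda$.

We call a kernel in $(t,s)$ \emph{regular} if its absolute value, integrated in $s$, defines an operator of norm $O(1)$ on $L^q(0,\infty)$. By duality and the change of variable $U$, the theorem will follow for every $p$ once we prove that
\begin{equation}\label{eq:goal}
 K(t,s)-r^{1/q}\rho^{1/q'}\sinc(x-x')\one_{\{\Delta\le2\}}
\end{equation}
is regular and is $O(\delta(r))$ for $\Delta\le2$, where $\delta(r)=r/\sqrt{N(r)}$. We will use two kinds of regular kernels:
\begin{equation}\label{eq:regular}
 \frac{\alpha(t)}{1+\alpha(t)^2(t-s)^2}\quad\mbox{and}\quad
 w(r)^{-1/q}\,\frac{\sqrt{r\rho}}{r+\rho}\,w(\rho)^{-1/q'} .
\end{equation}
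For every positive measurable $\alpha$, the first is dominated by the Hardy--Littlewood maximal operator $\mathcal M$, which is bounded since $q>1$. Because $|dt|=w(r)\,dr/r$, the second is isometrically equivalent to convolution with the kernel $\varphi$ of \eqref{eq:cauchy}.

\emph{Deformation of the contours.}
We put $\langle u\rangle=\max\{-1,\min\{1,u\}\}$ and fix a small absolute constant $\varepsilon>0$. The new contours $\gamma$ and $\gamma'$ are symmetric about the real axis. In the upper half-plane they follow the curves
\[
 \zeta=iy\,e^{2i\varepsilon\langle\log(y/r)\rangle}\quad(y\ge r/e)
 \qquad\mbox{and}\qquad
 z=iy\,e^{-i\varepsilon\langle\log(y/\rho)\rangle}\quad(y\ge y_*).
\]
The two halves of $\gamma$ are joined by the arc of $|\zeta|=r/e$ that crosses the positive axis. For $p<\infty$, we take $y_*=0$. For $p=\infty$, we take $y_*=\min\{r,\rho\}/e$ and join the halves of $\gamma'$ by the arc of $|z|=y_*$ that crosses the negative axis.

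The contours meet at exactly two points $z_0$ and $\bar z_0$, where $\Im z_0>0$. The modulus $|z_0|$ lies between $r$ and $\rho$, and $|\log(|z_0|/r)|=\min\{1/2,\Delta/3\}$. Hence
\begin{equation}\label{eq:z0}
 |z_0-ir|\lesssim r\Delta,\qquad(t-s)\Re z_0\le-c\min\{1,\Delta\}\,r|t-s| .
\end{equation}
In logarithmic coordinates, the two curves are graphs of Lipschitz functions. The first is nondecreasing and has slope $2\varepsilon$ within distance $1/2$ of the crossing, and the second is nonincreasing. Each circular arc is separated from the other contour in argument or in modulus. Thus, for $\zeta\in\gamma$ and $z\in\gamma'$,
\begin{equation}\label{eq:transversal}
 |z-\zeta|\gtrsim\begin{cases}|z-z_0|+|\zeta-z_0|,&\Im z\ge0,\ \Im\zeta\ge0,\\ |z|+|\zeta|,&\Im z\,\Im\zeta\le0.\end{cases}
\end{equation}

We put $H(z)=(2\pi i)^{-1}\int_\gamma F(\zeta)(z-\zeta)^{-1}d\zeta$. The inner integral in \eqref{eq:kernel}, divided by $2\pi i$, continues analytically to the function that equals $H$ to the right of $\gamma$ and $H+F$ to the left of $\gamma$. We can now move $\Gamma'$ to $\gamma'$ without crossing a pole of $F^*$. For $p<\infty$, the singularity at the origin is $O_\Lambda(|z|^{-1/2})$ and does not contribute. The part of $\gamma'$ to the left of $\gamma$ runs from $\bar z_0$ to $z_0$, and $FF^*=e^{(t-s)z}$. Therefore,
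\begin{equation}\label{eq:split}
 K(t,s)=K_{\rm res}+\frac1{2\pi i}\int_{\gamma'}H(z)F^*(z)\,dz,\qquad
 K_{\rm res}=\frac{\Im e^{(t-s)z_0}}{\pi(t-s)} .
\end{equation}

We next bound the integrands. With $\Theta(r,y)=\min\{1,|\log(y/r)|\}\,y|T(y)-T(r)|$, we claim that
\begin{equation}\label{eq:envelope}
 |F(\zeta)|\lesssim v(|\zeta|)e^{-c\Theta(r,|\zeta|)}\quad(\zeta\in\gamma),\qquad
 |F^*(z)|\lesssim\frac{e^{-c\Theta(\rho,|z|)}}{v(|z|)}\quad(z\in\gamma').
\end{equation}
Let $\zeta\in\gamma$ lie off the arc, and put $y=|\zeta|$ and $\sigma=\Re\zeta/y$. Then $|\sigma|\asymp\varepsilon\min\{1,|\log(y/r)|\}$, and $\sigma$ has the sign of $T(y)-t$. Lemma~\ref{lem:blaschke}(ii) gives
\[
 \log|B(\zeta)e^{t\zeta}|\le1-|\sigma|\,y|T(y)-t|+2|\sigma|^3N(y).
\]
By \eqref{eq:T-distance}, we can fix $\varepsilon$ so that the last term is at most half of $|\sigma|\,y|T(y)-t|$. Now \eqref{eq:G1} gives the claim. The same calculation applies to $F^*$, and on the arcs we use \eqref{eq:G2} and \eqref{eq:G3}.

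For $y\ge e^{-3}r$, \eqref{eq:T-distance} gives $\Theta(r,y)\gtrsim N(r)\log^2(y/r)$. Since $|rv'/v|\le1$, it follows that, on the upper halves of the contours and for $|z|\ge e^{-3}\rho$,
\begin{equation}\label{eq:peak}
 |F(\zeta)|\lesssim v(r)\Bigl(1+\frac{|\zeta-ir|}{\delta(r)}\Bigr)^{-5},\qquad
 |F^*(z)|\lesssim\frac1{v(\rho)}\Bigl(1+\frac{|z-i\rho|}{\delta(\rho)}\Bigr)^{-5}.
\end{equation}
On each upper half, arc length is comparable to distance. Hence \eqref{eq:transversal} and \eqref{eq:peak} imply
\begin{equation}\label{eq:H}
 |H(z)|\lesssim\frac{v(r)\delta(r)}{r+|z|}
 \qquad\mbox{if }z\in\gamma'\mbox{ and }|\log(|z|/r)|\ge1,\mbox{ or if }|z|\le e^{-2}r .
\end{equation}
The choice of $v$ enters through the identity
\begin{equation}\label{eq:weight}
 \frac{v(r)\delta(r)\delta(y)}{v(y)(r+y)}=w(r)^{-1/q}k(r,y)\,w(y)^{-1/q'},\qquad
 k(r,y)=\begin{cases}\dfrac{\sqrt{ry}}{r+y},&p<\infty,\\[2ex]\dfrac r{r+y}\dfrac{\omega(y)}{\omega(r)},&p=\infty.\end{cases}
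\end{equation}
For $p=\infty$ and $y\ge r$, we still have $k(r,y)\le\sqrt{ry}/(r+y)$.

We first dispose of the \emph{tail} of $\gamma'$, by which we mean the set where $|z|<e^{-3}\rho$ and $|\log(|z|/r)|>1$. For $p=\infty$, the choice of $y_*$ places it in $|z|>er$. On the tail, $\Theta(\rho,y)=y|T(y)-s|\gtrsim N(y)$, so the exponential in \eqref{eq:envelope} absorbs any power of $N(y)$. By \eqref{eq:H} and \eqref{eq:weight}, its contribution to \eqref{eq:split} is at most a constant times
\[
 K_0(t,s)=w(r)^{-1/q}\int_0^{e^{-3}\rho}\frac{\sqrt{ry}}{r+y}\,y^{1/q'}e^{-cy|T(y)-s|}\frac{dy}y .
\]
Since $1/y\le w(y)$, we have
\[
 w(r)^{1/q}\int_0^\infty K_0(t,s)|f(s)|\,ds\lesssim
 \int_0^\infty\frac{\sqrt{ry}}{r+y}\,w(y)^{1/q}(\mathcal Mf)(T(y))\frac{dy}y .
\]
Thus $K_0$ is regular. If $\Delta\le2$, then $|T(y)-s|\gtrsim w(r)$ on the tail, and $K_0\lesssim1/w(r)$.

\emph{Comparable scales.}
Let $\Delta\le2$. We abbreviate $N=N(r)$, $w=w(r)$, and $\delta=\delta(r)$. By \eqref{eq:slow},
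\begin{equation}\label{eq:scales}
 |x'-x|\asymp N\Delta,\qquad r(t-s)=(x'-x)(1+O(\Delta)),\qquad\delta|t-s|\asymp\sqrt N\Delta .
\end{equation}
We claim that
\begin{equation}\label{eq:near}
 |K(t,s)-r\sinc(x-x')|\lesssim\frac1w+\frac\delta{1+N\Delta^2}.
\end{equation}
The set $|z|<e^{-3}\rho$ belongs to the tail and has been treated. In the remaining double integral, the parts with $z$ and $\zeta$ in opposite half-planes are $O(\delta^2/r)=O(1/w)$. We denote the part with both variables in the upper half-plane by $K_+$. The last part is $\overline{K_+}$.

For $a_0,b_0\in\R$, we have
\begin{equation}\label{eq:elementary}
 \iint_{\R^2}\frac{(1+|a|)^{-3}(1+|b|)^{-3}}{|a-a_0|+|b-b_0|}\,da\,db\lesssim\frac1{1+|a_0|+|b_0|}.
\end{equation}
This follows by separating the region where the denominator is less than $(1+|a_0|+|b_0|)/2$. We apply it with arc length measured from $ir$ and $i\rho$ in units of $\delta$. Since $|z_0-ir|+|z_0-i\rho|\gtrsim r\Delta$, \eqref{eq:transversal} and \eqref{eq:peak} give $|K_+|\lesssim\delta/(1+\sqrt N\Delta)$.

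Suppose that $\Delta\le N^{-1/2}$. Then $|t-s||z_0-ir|\lesssim1$, and \eqref{eq:z0} gives $K_{\rm res}=r\sinc(r(t-s))+O(r\Delta)$. As $u\sinc'(u)$ is bounded, \eqref{eq:scales} allows us to replace $r(t-s)$ by $x'-x$ with the same error. Since $r\Delta\le\delta$, this proves \eqref{eq:near}.

Suppose now that $\Delta>N^{-1/2}$. Then \eqref{eq:z0} gives $K_{\rm res}=O(\delta/(N\Delta^2))$. In $K_+$ we write
\[
 \frac1{z-\zeta}=\frac1{i(\rho-r)}+\frac{(\zeta-ir)-(z-i\rho)}{i(\rho-r)(z-\zeta)}
\]
and apply \eqref{eq:elementary} to the second term. We obtain
\[
 K_+=\frac{\mathcal I\,\mathcal I^*}{i(\rho-r)}+O\Bigl(\frac\delta{N\Delta^2}\Bigr),\qquad
 \mathcal I=\frac1{2\pi i}\int F\,d\zeta,\quad\mathcal I^*=\frac1{2\pi i}\int F^*dz,
\]
where the integrals run over the parts of the contours used in $K_+$.

To evaluate $\mathcal I$, we put $\zeta=ire^\xi$. The derivative of $\log B(\zeta)+\tau(r)\zeta$ in $\xi$ is $ire^\xi(\tau(r)-\tau(re^\xi))$. It vanishes at $\xi=0$, where its own derivative is $i\nu(r)$. It is $O(N)$ for $|\Re\xi|\le2$ and $|\Im\xi|\le\pi/4$, since $|\lambda^2+r^2e^{2\xi}|\gtrsim\lambda^2+r^2$ there. Cauchy's estimates and \eqref{eq:G1} therefore give
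\[
 \log\frac{F(ire^\xi)}{F(ir)}=\frac{iN\xi^2}2+O(|\xi|+N|\xi|^3),\qquad\xi=(1+2i\varepsilon)u,\quad|u|\le1 .
\]
On this segment, both $F(\zeta)/F(ir)$ and $e^{iN\xi^2/2}$ are $O(e^{-cNu^2})$. Their difference thus has integral $O(1/N)$, and \eqref{eq:peak} controls the rest of the contour. The same argument applies to $F^*$. Evaluating the Gaussian integrals, we find
\[
 \mathcal I=\frac{\delta(r)F(ir)}{\sqrt{2\pi}}\bigl(e^{i\pi/4}+O(N^{-1/2})\bigr),\qquad
 \mathcal I^*=\frac{\delta(\rho)F^*(i\rho)}{\sqrt{2\pi}}\bigl(e^{-i\pi/4}+O(N^{-1/2})\bigr).
\]
The argument of $B(ir)e^{irT(r)}$ has derivative $(1-N(r))/r$. Together with \eqref{eq:G1} and \eqref{eq:slow}, this gives
\[
 F(ir)F^*(i\rho)=e^{i(x'-x)}(1+O(\Delta)),\qquad
 \frac{\delta(r)\delta(\rho)}{\rho-r}=\frac r{x'-x}(1+O(\Delta)).
\]
Since $N^{-1/2}<\Delta$ and $r\Delta/|x'-x|\asymp1/w$, we conclude that
\[
 K_+=\frac{re^{i(x'-x)}}{2\pi i(x'-x)}+O\Bigl(\frac1w+\frac\delta{N\Delta^2}\Bigr).
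\]
Adding the complex conjugate proves \eqref{eq:near}.

Replacing the factor $r$ in \eqref{eq:near} by $r^{1/q}\rho^{1/q'}$ costs another $O(1/w)$. We have $|t-s|\lesssim w$ and $1/w\le\delta$. Hence the part of \eqref{eq:goal} with $\Delta\le2$ is $O(\delta)$ and is dominated by kernels of the first kind in \eqref{eq:regular}, with $\alpha=1/w$ and $\alpha=\delta$.

\emph{Distant scales.}
Let $\Delta>2$. Then $r|t-s|\gtrsim1$, and \eqref{eq:z0} gives $|K_{\rm res}|\lesssim re^{-cr|t-s|}$, which is regular.

Next we consider the points $z\in\gamma'$ for which $y=|z|$ satisfies $|\log(y/r)|\le1$. There $|T(y)-s|\gtrsim w(y)\gtrsim|T(y)-t|$, so $\Theta(\rho,y)\gtrsim r|t-s|$. By \eqref{eq:envelope}, \eqref{eq:peak}, and \eqref{eq:elementary} with unit of length $r$, these points also contribute $O(re^{-cr|t-s|})$.

Apart from the tail, there remains the set where $|z|\ge e^{-3}\rho$ and $|\log(|z|/r)|>1$. We denote its contribution by $K_1$. By \eqref{eq:peak}, \eqref{eq:H}, and \eqref{eq:weight},
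\begin{equation}\label{eq:K1}
 |K_1(t,s)|\lesssim w(r)^{-1/q}k(r,\rho)\,w(\rho)^{-1/q'} .
\end{equation}
This is dominated by the second kernel in \eqref{eq:regular}, unless $p=\infty$ and $\rho<e^{-2}r$.

\emph{Long gaps.}
Let $p=\infty$ and $\rho<e^{-2}r$. Here \eqref{eq:K1} is insufficient, because $\omega$ is nearly constant across a long gap of $E$. We put $\beta(\rho)=\dist(\log\rho,E\cup\{\log r\})$ and prove the stronger bound
\begin{equation}\label{eq:gap}
 |K_1(t,s)|\lesssim e^{-\beta(\rho)}\,\frac{\omega(\rho)}{\omega(r)\,w(\rho)} .
\end{equation}
By \eqref{eq:K1}, we may assume that $\beta(\rho)\ge\beta_0+1$. We put $y_\pm=\rho e^{\pm(\beta(\rho)-\beta_0)}$. Then $y_+\le e^{-2}r$. The interval $[y_-,y_+]$ contains no node, $N\le2$ on it, and \eqref{eq:G3} holds on both circles $|z|=y_\pm$.

In the disk $|z|\le y_+$, the only poles of $HF^*$ are nodes. By the residue theorem, we may replace the part of $\gamma'$ in this disk by the circle $|z|=y_-$ together with the arc of $|z|=y_+$ that crosses the positive axis. On the small circle, $|z||\tau(y_-)-s|\le3$ and $1/v(y_-)\lesssim1/v(\rho)$. Thus $|F^*|\lesssim1/v(\rho)$ there. On the new arc, \eqref{eq:G3} gives the bound in \eqref{eq:envelope}. Hence $|F^*(z)|\lesssim v(\rho)^{-1}(\rho/|z|)^5$ on that arc and on the part of $\gamma'$ outside the disk. Using \eqref{eq:H}, we get
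\[
 |K_1|\lesssim\frac{v(r)\delta(r)}{r}\,\frac{\rho}{v(\rho)}\Bigl(\frac{y_-}\rho+\Bigl(\frac\rho{y_+}\Bigr)^4\Bigr).
\]
Since $\delta(\rho)\asymp\rho$, \eqref{eq:weight} turns this into \eqref{eq:gap}.

If $\log y_0\in E$, then $\nu/N\gtrsim1$ on $[y_0/e,y_0]$ by \eqref{eq:slow}. The point of $E\cup\{\log r\}$ nearest to $\log\rho$ is at most $\log r$. Consequently,
\[
 e^{-\beta(\rho)}\lesssim\frac\rho r+\int_0^re^{-|\log(\rho/y)|}\frac{\nu(y)}{N(y)}\frac{dy}y .
\]
We also have $\omega(\rho)\le\omega(y)e^{|\log(\rho/y)|/2}$. Since $|ds|=w(\rho)\,d\rho/\rho$, the definition of $\omega$ yields
\[
 \int_{\rho<e^{-2}r}|K_1(t,s)|\,ds\lesssim1+\frac1{\omega(r)}\int_0^r\omega(y)\frac{\nu(y)}{N(y)}\frac{dy}y\le3 .
\]
Thus this last part of \eqref{eq:goal} is regular. Finally, $S$ is bounded because $N$ is bounded for a finite set $\Lambda$, and so $P$ is bounded.
\end{proof}

\subsection{Comparison with trigonometric polynomials}
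If $g\in UX_\Lambda^p$, then $g=Sg+Rg$. The theorem therefore gives
\begin{equation}\label{eq:S-on-X}
 \norm{Sg}_p\lesssim\norm g_p,\qquad g\in UX^p_\Lambda,
\end{equation}
even at the endpoints, where the norm of $S$ itself may be large. We localize this inequality. We fix a real function $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$ and $\sum_{k\in\Z}\chi(u-k)^2=1$, and put
\[
 \chi_k(x(r))=\chi(\log r-k),\qquad I_k=\{x(r):|\log r-k|\le3\},\qquad N_k=N(e^k).
\]
The intervals $I_k$ have bounded overlap, $|I_k|\asymp N_k$, and $|\chi_k'|\lesssim1/N_k$. If $x\in\supp\chi_k$, then $\Delta\le2$ implies $x'\in I_k$, and $\Delta>2$ implies $|x-x'|\gtrsim N_k$.

\begin{proposition}\label{prop:upper}
For each $p\in[1,\infty]$, the spaces $X_\Lambda^p$ with finite $\Lambda$ factor uniformly through $Z_p$. The projection of Theorem~\ref{thm:collocation} satisfies $\norm P\lesssim1$ for $1<p<\infty$, and $\norm P\lesssim\log(1+d(\Lambda))$ for $p\in\{1,\infty\}$.
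\end{proposition}
\begin{proof}
The kernel of $S$ vanishes unless $|x-x'|\lesssim d(\Lambda)$, which gives the logarithmic bound. For the rest we may use complex scalars, since the real space factors through the complex one and $Z_p\simeq Z_p\oplus Z_p$.

We put $n=n_k=\lceil|I_k|\rceil$. Let $Q_k$ be the interval of length $2\pi n$ concentric with $I_k$, regarded as a circle, and let $D_k$ be the Fourier partial sum of degree $n$ on $Q_k$. Its kernel $(2\pi n)^{-1}\sum_{|j|\le n}e^{iju/n}$ equals $\sinc u+O(1/n)$ for $|u|\le3\pi n/2$. On $Q_k\times Q_k$, the operator $D_k\chi_k-\chi_kS$ has the kernel
\[
 D_k(x-x')\bigl(\chi_k(x')-\chi_k(x)\bigr)+\chi_k(x)\bigl(D_k(x-x')-S(x,x')\bigr)=O(1/n),
\]
which vanishes for $x'\notin I_k$. This estimate and its transpose give
\begin{equation}\label{eq:commutator}
 \norm{D_k(\chi_kg)}_p\le\norm{\chi_kSg}_p+C\norm g_{L^p(I_k)},\qquad
 \norm{S(\chi_kh)}_p\le\norm{D_kh}_p+C\norm h_p .
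\end{equation}
Moreover, $S(\chi_kh)$ is supported in $I_k$.

Let $\mathcal W_k$ be $L^p(Q_k)$ with the norm $\norm h_p+\norm{D_kh}_p$. Let $\mathcal W$ be the $\ell^p$-sum of these spaces, where for $p=\infty$ we now mean the $\ell^\infty$-sum. By \eqref{eq:S-on-X} and \eqref{eq:commutator}, the maps
\[
 UX^p_\Lambda\ni g\longmapsto(\chi_kg)_k\in\mathcal W,\qquad
 \mathcal W\ni(h_k)_k\longmapsto(S+R)\sum_k\chi_kh_k\in UX^p_\Lambda
\]
have norms $O(1)$, and their composition is the identity. For $1<p<\infty$, the theorem of M.~Riesz gives $\norm{D_k}\lesssim1$. The first map then has norm $O(1)$ on all of $L^p(\R)$, and so $\norm P\lesssim1$.

It remains to factor $\mathcal W_k$. We use the angle $\theta=x/n$. Let $V$ be the de la Vall\'ee Poussin operator whose multiplier is $1$ for $|j|\le n$ and $0$ for $|j|\ge2n$. The function $Vh-D_kh$ has frequencies in $n<|j|<2n$. Its positive and negative frequency parts $h_\pm$ are obtained by translating the multiplier of $V$ by $\pm2n$, so $\norm{h_\pm}_p\lesssim\norm h_{\mathcal W_k}$. With $e_n=e^{i(2n+1)\theta}$, the maps
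\[
 h\longmapsto(h,\,D_kh,\,\bar e_nh_+,\,e_nh_-),\qquad
 (g,a,b,b')\longmapsto g-Vg+a+e_nb+\bar e_nb'
\]
factor $\mathcal W_k$ uniformly through $L^p\oplus\TT_n^p\oplus\TT_n^p\oplus\TT_n^p$. The second map is bounded because $D_k$ sends the displayed sum to $a$.

As $|k|\to\infty$, we have $N_k\to1$. Thus, for all but finitely many $k$, the norm of $\mathcal W_k$ is uniformly equivalent to the $L^p$ norm. Hence $X^p_\Lambda$ factors uniformly through the sum of one $L^p$ space and finitely many spaces $\TT_n^p$. Since $X^p_\Lambda$ is finite dimensional, the $L^p$ space can be replaced by some $\ell^p_m$. Lemma~\ref{lem:model} completes the proof.
\end{proof}

In the other direction, a large cluster of exponents carries a complemented copy of $\TT^p_m$. Here we use part (ii) of the theorem.

\begin{proposition}\label{prop:lower}
Let $\Lambda$ be finite and $m\ge1$. Suppose that $N_k\ge Cm^4$ for some $k\in\Z$, where $C$ is sufficiently large in terms of $p$. Then there are operators $J:\TT_m^p\to X_\Lambda^p$ and $L:L^p(0,\infty)\to\TT_m^p$ such that
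\[
 \norm J\lesssim1,\qquad\norm{L|_{X^p_\Lambda}}\lesssim1,\qquad\norm{LJ-\Id}\le\tfrac14,\qquad
 \norm{Lf}\lesssim m\norm f_{(T(e^{k+1}),T(e^{k-1}))}.
\]
\end{proposition}
\begin{proof}
We move the origin to $x(e^k)$ and put $M=m+1/2$. We fix a real Schwartz function $\psi$ with $\int\psi^2=1$ and Fourier transform supported in $(-1/2,1/2)$. For $2\pi$-periodic $a$ and for $g$ on $\R$, we define
\[
 \Psi a(x)=M^{-1/p}\psi(x/M)a(x/M),\qquad
 \Pi g(\theta)=2\pi M^{1/p}\sum_{l\in\Z}\psi(\theta+2\pi l)\,g(M(\theta+2\pi l)).
\]
Both maps have norm $O(1)$ between the $L^p$ spaces. Moreover,
\[
 \norm{\Psi a}_1\lesssim M^{1-1/p}\norm a_p,\qquad\norm{\Pi g}_p\lesssim M^{1/p}\norm g_\infty .
\]
The $j$th Fourier coefficient of $\Pi g$ is $M^{1/p-1}\int g(x)\psi(x/M)e^{-ijx/M}dx$. The functions $\psi(x/M)e^{ijx/M}$ have disjoint spectra, which lie inside $(-1,1)$ for $|j|\le m$ and outside $[-1,1]$ otherwise. Let $S_\infty$ be convolution with $\sinc$, and let $D$ be the partial sum of degree $m$. It follows that $\Pi\Psi=\Id$, that $S_\infty\Psi=\Psi$ on $\TT^p_m$, and that $\Pi S_\infty=D\Pi$ on $L^1(\R)$. We set
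\begin{equation}\label{eq:JL}
 Ja=PU^{-1}(\chi_k\Psi a),\qquad Lf=D\Pi(\chi_kUf).
\end{equation}
Both maps preserve real functions. The last inequality in the statement follows from $\norm D\lesssim m$.

The kernel of $S_\infty\chi_k-\chi_kS$ is $O(1/N_k)$ and vanishes for $x'\notin I_k$. Hence
\[
 \norm{S_\infty(\chi_kg)-\chi_kSg}_\infty\lesssim N_k^{-1/p}\norm g_p,\qquad
 |S(\chi_k\Psi a)-\chi_k\Psi a|\lesssim N_k^{-1}\norm{\Psi a}_1\one_{I_k}.
\]
Since $M\le N_k$, the first estimate and \eqref{eq:S-on-X} bound $L$ on $X^p_\Lambda$. The second bounds $J$.

On $\supp\chi_k$, Theorem~\ref{thm:collocation}(ii) gives $|R(\chi_k\Psi a)|\lesssim N_k^{-1/2}\norm{\Psi a}_1$. Also $|\chi_k^2(x)-1|\lesssim|x|/N_k$ and $\norm a_\infty\lesssim M\norm a_p$. As $M\le\sqrt{N_k}$, these bounds give
\[
 \norm{\chi_kUJa-\Psi a}_\infty\lesssim M^{1-1/p}N_k^{-1/2}\norm a_p .
\]
Applying $D\Pi$, we obtain $\norm{LJ-\Id}\lesssim M^2N_k^{-1/2}$. This is at most $1/4$ when $C$ is large.
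\end{proof}

\subsection{The classification and the basis problem}
The two propositions supply the hypotheses of the two parts of Lemma~\ref{lem:local}.

\begin{theorem}\label{thm:classification}
Let $\Lambda$ be an infinite increasing sequence of nonnegative exponents satisfying \eqref{eq:muntz}. The following assertions hold for real and for complex scalars.
\begin{enumerate}
\item If $1<p<\infty$, then $M^p_\Lambda\simeq\ell^p$.
\item If $d(\Lambda)<\infty$, then $M^1_\Lambda\simeq\ell^1$ and $M_\Lambda^\infty\simeq c_0$.
\item If $d(\Lambda)=\infty$, then $M^1_\Lambda\simeq Z_1$ and $M_\Lambda^\infty\simeq Z_\infty$.
\end{enumerate}
In particular, $M_\Lambda^p$ has a Schauder basis for every $p\in[1,\infty]$.
\end{theorem}
\begin{proof}
We pass to the exponential model $X=X^p_\Lambda$. In cases (i) and (ii), Proposition~\ref{prop:upper} shows that the spaces $X_n$ are uniformly complemented in $L^p$. They therefore factor uniformly through $\ell^p$, or through $c_0$ if $p=\infty$. By Lemma~\ref{lem:local}(i), so does $X$, and Pe\l czy\'nski's theorem gives the isomorphism.

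In case (iii), Proposition~\ref{prop:upper} and Lemmas~\ref{lem:local}(i) and~\ref{lem:model} show that $X$ factors through $Z_p$. For the converse, we verify the hypothesis of Lemma~\ref{lem:local}(ii) with $F_m=\TT^p_m$. By \eqref{eq:muntz}, the series that define $T$ and $N$ converge locally uniformly for the whole sequence $\Lambda$, and $T(r)\to0$ as $r\to\infty$. Since $d(\Lambda)=\infty$, the numbers $N_k$ are unbounded as $k\to+\infty$. Given $m$ and $\delta>0$, we choose $k$ with $N_k>Cm^4$ and $T(e^{k-1})<\delta$.

For all large $n$, Proposition~\ref{prop:lower} applies to the first $n$ exponents and gives operators $J^{(n)}$ and $L^{(n)}$. By \eqref{eq:JL}, each Fourier coefficient of $L^{(n)}f$ is the integral of $f$ against a continuous function built from $T$, $N$, $\chi$, and $\psi$. These functions are supported in a common compact subset of $(0,\delta)$ and converge uniformly as $n\to\infty$. Thus $L^{(n)}$ converges in operator norm to an operator $L$. It has norm $O(1)$ on $\bigcup_nX_n$, hence on $X$, and $\norm{Lf}\lesssim m\norm f_{(\delta',\delta)}$ for some $\delta'>0$. For large $n$, we have $\norm{LJ^{(n)}-\Id}\le1/2$, and we take $J=J^{(n)}(LJ^{(n)})^{-1}$.

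Lemma~\ref{lem:local}(ii) now shows that $Z_p$ factors through $X$. The decomposition method gives $X\simeq Z_p$. The existence of bases follows from Lemma~\ref{lem:model}.
\end{proof}

\section{The obstruction at the endpoints}\label{sec:endpoint}
Clusters of exponents do not affect the isomorphism type for $1<p<\infty$, because Fourier partial sums are uniformly bounded in that range. The following classical facts show that they do affect it at the endpoints.

\begin{lemma}\label{lem:obstruction}
If $\TT_n^\infty$ factors through $C[0,1]$ or $c_0$ with constant $K$, then $K\gtrsim\log n$. If $\TT^1_n$ factors through an $L^1$ space with constant $K$, then $K\gtrsim\sqrt{\log n}$.
\end{lemma}
\begin{proof}
In the first case, $\TT_n^\infty$ factors through some $\ell^\infty_m$ with constant $2K$. The Hahn--Banach theorem then gives a projection of $C(\T)$ onto $\TT_n^\infty$ of norm at most $2K$. Averaging this projection over rotations yields the Fourier partial sum, whose norm has order $\log n$.

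In the second case, we complexify and identify $\TT^1_n$ with the polynomials of degree at most $2n$ in $H^1$. We put $m=\lfloor\log_2(2n)\rfloor$. By Paley's inequality, the map $a\mapsto(\widehat a(2^j))_{j=1}^m$ into $\ell^2_m$ has norm $O(1)$. By Grothendieck's theorem, every operator from an $L^1$ space to a Hilbert space is absolutely summing, with a universal constant. Testing this on the monomials $z^{2^j}$ gives
\[
 m\lesssim K\sup_{|\epsilon_j|=1}\Bigl\|\sum_{j=1}^m\epsilon_jz^{2^j}\Bigr\|_1\lesssim K\sqrt m .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:complemented}
There are exactly two isomorphism types of infinite-dimensional M\"untz spaces in $C[0,1]$, and exactly two in $L^1(0,1)$. In either space, $M^p_\Lambda$ is complemented if and only if $d(\Lambda)<\infty$. For $1<p<\infty$, every M\"untz space is complemented in $L^p(0,1)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:obstruction}, $Z_\infty$ factors through neither $c_0$ nor $C[0,1]$, and $Z_1$ factors through neither $\ell^1$ nor $L^1(0,1)$. With Theorem~\ref{thm:classification}, this proves the first assertion and the necessity of $d(\Lambda)<\infty$. If $p=\infty$ and $d(\Lambda)<\infty$, then $M_\Lambda^\infty\simeq c_0$ is complemented in the separable space $C[0,1]$ by Sobczyk's theorem.

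In the remaining cases, $p<\infty$ and Proposition~\ref{prop:upper} gives uniformly bounded projections $P_n$ of $L^p(0,\infty)$ onto $X_n$. By Lemma~\ref{lem:smooth}, the sequence $(P_nf)$ is relatively compact in $L^p(\delta,\infty)$ for every $\delta>0$. Its limit along a fixed free ultrafilter defines a bounded linear operator $P$ on $L^p(0,\infty)$. Every translate $Pf(\cdot+\delta)$ belongs to $X$, and letting $\delta\to0$ gives $Pf\in X$. Since $P$ fixes every $X_n$, it is a projection onto $X$.
\end{proof}

The finite-dimensional estimates also determine the order of the projection constant.

\begin{corollary}\label{cor:constant}
Let $\Lambda\subset(0,\infty)$ be a nonempty finite set. The least norm of a projection from $C[0,1]$ onto $\operatorname{span}\{x^\lambda:\lambda\in\Lambda\}$ lies between two absolute constant multiples of $\log(1+d(\Lambda))$. The collocation projection at the nodes of Lemma~\ref{lem:nodes} attains this order.
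\end{corollary}
\begin{proof}
The upper bound is contained in Proposition~\ref{prop:upper}. For the lower bound we may assume that $d(\Lambda)$ is large. By \eqref{eq:slow}, Proposition~\ref{prop:lower} applies with some $m\asymp d(\Lambda)^{1/4}$. A projection of norm $K$ then factors $\TT_m^\infty$ through $C[0,1]$ with constant $O(K)$, and Lemma~\ref{lem:obstruction} gives $K\gtrsim\log m$.
\end{proof}

\section*{Declaration of AI use}
The arguments and the text of this paper were produced by an AI system, Claude (Anthropic). They have not been refereed.

\end{document}
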